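\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Prop}{Proposition}[section]
\newtheorem{Def}[Prop]{Definition}
\newtheorem{Lem}[Prop]{Lemma}
\newtheorem{Thm}[Prop]{Theorem}
\newtheorem{Cor}[Prop]{Corollary}
\newtheorem*{nThm}{Theorem}
\newtheorem*{nCor}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\n}{\nabla}
\newcommand{\na}{\nabla^{*}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\df}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ric}{ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\dv}{div}
\newcommand{\<}{\langle}
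\renewcommand{\>}{\rangle}

\title{Global rigidity of Einstein metrics obtained from hyperbolic cone-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\bf Abstract}

\smallskip\noindent
We show that infinitely many closed $4$-manifolds, none homotopy equivalent to a locally symmetric space, carry exactly one Einstein metric up to scaling and diffeomorphism. The metrics are obtained by deforming hyperbolic cone-manifolds whose angles are close to $2\pi$. In every dimension $n\geq4$, the same construction gives closed non-hyperbolic Einstein manifolds whose curvature is arbitrarily close to $-1$, both uniformly and in $L^2$.

\medskip\noindent{\bf R\'esum\'e}

\smallskip\noindent
Nous construisons une infinit\'e de vari\'et\'es ferm\'ees de dimension $4$, qui n'ont pas le type d'homotopie d'un espace localement sym\'etrique, et qui portent une et une seule m\'etrique d'Einstein \`a homoth\'etie et diff\'eomorphisme pr\`es. En toute dimension $n\geq4$, nous obtenons des vari\'et\'es d'Einstein ferm\'ees non hyperboliques de courbure arbitrairement proche de $-1$.

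\section{Introduction}

Besson, Courtois and Gallot proved in \cite{BCG} that a closed hyperbolic $4$-manifold has only one Einstein metric, up to scaling and diffeomorphism. LeBrun \cite{LeB95} proved the same for compact quotients of the complex hyperbolic plane. Earlier, Berger and Hitchin had shown that Einstein metrics on the $4$-torus are flat and that those on a K3 surface are hyperk\"ahler (see \cite{Besse}, chapter 6, and the survey \cite{LeB26}). As far as we know, these manifolds and their finite quotients are the only closed Einstein manifolds of dimension at least $4$ on which all Einstein metrics have been determined.

Each of these proofs identifies the equality case of a sharp inequality, and this forces the metric to be locally symmetric or of special holonomy. Koiso's method \cite{Koiso} needs no such structure, but it only gives infinitesimal and local rigidity. Montcouquiol \cite{Mon} carried it over to hyperbolic cone-manifolds with angles less than $2\pi$, extending the three-dimensional theorem of Hodgson and Kerckhoff \cite{HK}: an infinitesimal Einstein deformation that fixes the angles is trivial.

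Changing the angles does produce new Einstein manifolds. Anderson \cite{And06} and Bamler \cite{Bam} filled hyperbolic cusps. Fine and Premoselli \cite{FP} in dimension $4$, then Hamenst\"adt and J\"ackel \cite{HJ} in all dimensions, found negatively curved Einstein metrics on some of the branched covers of Gromov and Thurston \cite{GT}. In all these examples the curvature differs from $-1$ by a definite amount somewhere, and it is not known whether the manifold has other Einstein metrics.

Our aim is to construct, from hyperbolic cone-manifolds, Einstein $4$-manifolds with holonomy $SO(4)$ which are not locally symmetric and for which global rigidity holds.

\subsection{Presentation of the results}

Einstein metrics of negative scalar curvature are normalized by $\ric=-(n-1)g$, and $W$ denotes the Weyl tensor. The main result is the following.

\begin{nThm}[\ref{main}]
For every $i>0$ there is $\eps>0$ with the following property. Let $(X,g_0)$ be a closed oriented $4$-manifold with
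$$\ric(g_0)=-3g_0,\qquad \inj(g_0)\geq i,\qquad \int_X|W|^2\leq\eps .$$
Let $(Y,g)$ be any closed oriented Einstein $4$-manifold with $\chi(Y)\leq\chi(X)$. Then every map $Y\to X$ of degree one is homotopic to a homothety.
\end{nThm}

Nothing is assumed about the curvature or the injectivity radius of $g$. It is essential that $\eps$ does not depend on the volume of $X$. With a volume bound, compactness and Koiso's theorem would make $g_0$ hyperbolic, and the statement would reduce to \cite{BCG}. Without one, there are other examples.

\begin{nThm}[\ref{exist}]
For every $n\geq4$ and $\eps>0$ there is a closed orientable Einstein $n$-manifold with
$$|\sec+1|\leq\eps,\qquad \int|W|^2\leq\eps,\qquad \inj\geq1/\eps,$$
which is not homotopy equivalent to a closed hyperbolic manifold.
\end{nThm}

Thus no pinching constant forces a closed negatively curved Einstein manifold to have constant curvature. Together the two theorems give:

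\begin{nCor}[\ref{unique}]
There are infinitely many closed $4$-manifolds, pairwise not homotopy equivalent and not homotopy equivalent to closed locally symmetric spaces, whose moduli space of Einstein metrics is a single point.
\end{nCor}

We do not prove uniqueness for $n\geq5$, where it is open even for hyperbolic manifolds. Theorem \ref{main} does not cover the examples of \cite{FP,HJ}, whose Weyl tensor is not small in $L^2$, nor those of \cite{And06}, which have collapsed regions.

The cone-manifolds are built in section \ref{cone}. We cut an arithmetic hyperbolic manifold along two hypersurfaces meeting at nearly a right angle, and reflect in the faces. The angle can be made to tend to $\pi/2$ while the volume of the intersection stays bounded. The idea of keeping the singular locus fixed along a sequence of covers is taken from \cite{HJ}, where it is done by subgroup separability. The use of Mostow rigidity on the faces comes from \cite{GT}. Section \ref{einstein} contains the perturbation theory, which rests on Koiso's estimate. Its existence part is a simple case of a theorem of Tian, see \cite{HJ22}.

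Section \ref{natural} recalls the natural maps of \cite{BCG}, and section \ref{ipp} contains the main estimate. For a target whose curvature is within $\delta$ of $-1$, the known bound is $\vol Y\geq(1-C\delta)\vol X$. This is useless here, because $\delta\vol X$ may be huge. We prove instead
$$\vol Y\geq\vol X-C\int_X|W|^2 .$$
The Einstein condition on the target cancels the first-order error in the Jacobian. One second-order term decays too slowly to be estimated pointwise, and we show that it is a divergence up to controlled errors. In section \ref{rigid}, the Gauss--Bonnet formula then shows that every Einstein metric on $Y$ is close to $g_0$, and local rigidity completes the proof.

Throughout, $c$ and $C$ are positive constants depending only on the dimension and on the lower bound $i$ for the injectivity radius. Manifolds are connected unless stated otherwise.

\section{Cone-manifolds and their smoothings}\label{cone}

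For $\beta>0$, let $\Hy^n_\beta$ be $\R^2\times\Hy^{n-2}$ with the metric
$$dr^2+\beta^2\sinh(r)^2d\theta^2+\cosh(r)^2g_{\Hy^{n-2}},\qquad\theta\in\R/2\pi\Z .$$
It is hyperbolic away from the axis $r=0$, where the cone angle is $2\pi\beta$.

\begin{Def}
A \emph{hyperbolic cone-manifold} is a closed manifold with a singular metric locally modelled on the spaces $\Hy^n_\beta$. It is \emph{$L$-thick} if each ball of radius $L$ is isometric to a ball in one of these spaces.
\end{Def}

For a smooth metric $g$, let $T(g)$ be the difference between its curvature tensor and the tensor of constant curvature $-1$ built from $g$. If $\ric=-(n-1)g$, then $T(g)=W$.

\begin{Lem}\label{smooth}
Let $X$ be an $L$-thick hyperbolic cone-manifold, $L\geq10$, with singular locus $\Sigma_X$. Suppose that $|\beta-1|\leq\eta$ along $\Sigma_X$, with $\eta$ small in terms of $n$. Then $X$ has a smooth metric $\hat g$, invariant under the isometries of $X$, with
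$$\|T(\hat g)\|_{C^3}\leq C\eta,\qquad\|T(\hat g)\|_{L^2}^2\leq C\eta^2\vol(\Sigma_X),\qquad\inj(\hat g)\geq L/2 .$$
\end{Lem}

\begin{proof}
Fix a smooth function $\varphi$ equal to $0$ near $0$ and to $1$ on $[1,\infty)$. In the tube $r\leq1$, replace $\beta$ by $1+(\beta-1)\varphi(r)$. The new metric depends smoothly on $\beta$ and is hyperbolic for $\beta=1$, which gives the first estimate. The second follows because $T(\hat g)$ is supported in the tube. The modified models are complete, simply connected and negatively curved, and each ball of radius $L/2$ for $\hat g$ is a ball in one of them. This gives the third estimate.
\end{proof}

\begin{Prop}\label{examples}
For every $n\geq4$ and $L\geq10$ there is $V>0$ with the following property. For every $\eta>0$ there is an orientable $L$-thick hyperbolic cone-manifold $X$ of dimension $n$, with $|\beta-1|\leq\eta$ and $\vol(\Sigma_X)\leq V$, which is not homotopy equivalent to a closed hyperbolic manifold.
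\end{Prop}

The rest of this section proves this proposition.

\subsection{Two nearly orthogonal hypersurfaces}

Let $\cO=\Z[\sqrt2]$, and let $\<\cdot,\cdot\>$ be the bilinear form of $-\sqrt2x_0^2+x_1^2+\dots+x_n^2$. Its Galois conjugate is positive definite. So the form is anisotropic over $\mathbb{Q}(\sqrt2)$, and its automorphisms with entries in $\cO$ act discretely and cocompactly on $\Hy^n$. By residual finiteness, we can fix a torsion-free subgroup $\Gamma\subset SO_0(n,1)$ of finite index in this group, with $\inj(\Gamma\backslash\Hy^n)>L$.

Consider the triples $(a,a',x)$, where $a,a'\in\cO^{n+1}$ are orthonormal and $x\in\Hy^n$ is orthogonal to both. If $x$ lies in a given compact set, then $a$ and $a'$ are bounded in both embeddings of $\cO$, so they take finitely many values. The quotient of the set of triples by $\Gamma$ is therefore a closed, possibly disconnected, hyperbolic $(n-2)$-manifold $\Sigma_0$. We set $V=4\vol(\Sigma_0)$.

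Let $m$ be a large integer and $v=e_1+me_2$. Choose a multiple $N$ of $m$ with
$$N^2>2(1+m^2)^2(1+\cosh2L),$$
and put
$$\Gamma'=\{\gamma\in\Gamma:\ \gamma e_1\equiv e_1,\ \gamma v\equiv v\pmod N\},\qquad M=\Gamma'\backslash\Hy^n .$$

Let $a\in\Gamma'a_0$ and $b\in\Gamma'b_0$, with $a_0,b_0\in\{e_1,v\}$. Suppose that the hyperplanes $a^\perp$ and $b^\perp$ are at distance at most $2L$. The number $\<a,b\>-\<a_0,b_0\>$ lies in $N\cO$. Its absolute value is at most $(1+m^2)(1+\cosh2L)$, and that of its conjugate is at most $2(1+m^2)$. Its norm is thus less than $N^2$ in absolute value, so
$$\<a,b\>=\<a_0,b_0\>.$$
If $a_0=b_0$, then $a-b$ is isotropic, and so $a=b$. If $a_0\neq b_0$, the two hyperplanes meet at the angle $\vartheta$ given by $\cos\vartheta=(1+m^2)^{-1/2}$.

It follows that $e_1^\perp$ and $v^\perp$ project to closed, embedded, two-sided hypersurfaces $Z_1,Z_2$ of $M$. They meet at the angle $\vartheta$ along a nonempty submanifold $\Sigma$. Moreover, a ball of radius $L$ in $\Hy^n$ meets at most one lift of each, and if it meets two lifts then they intersect.

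\begin{Lem}
We have $\vol(\Sigma)\leq\vol(\Sigma_0)$.
\end{Lem}

\begin{proof}
The manifold $\Sigma$ is the quotient by $\Gamma'$ of the set of triples $(a,b,x)$ with $a\in\Gamma'e_1$, $b\in\Gamma'v$ and $x\in a^\perp\cap b^\perp$. For such a triple $\<a,b\>=1$. The vector $a'=(b-a)/m$ is integral because $m$ divides $N$, and $(a,a')$ is orthonormal. This defines a local isometry $\Sigma\to\Sigma_0$.

It is injective. Indeed, if $\gamma\in\Gamma$ sends one triple to another, it sends a pair congruent to $(e_1,v)$ modulo $N$ to another such pair. Hence $\gamma\in\Gamma'$.
\end{proof}

Cut $M$ along $Z_1\cup Z_2$. The result is a compact, possibly disconnected, hyperbolic manifold with corners $Q$. Its faces have two colours, according to whether they come from $Z_1$ or $Z_2$. Its corners form four copies of $\Sigma$, with angles $\vartheta$ or $\pi-\vartheta$.

For each component $Q_j$ that has a corner, glue four copies of $Q_j$ indexed by $(\Z/2)^2$, so that the two generators act as reflections in the faces of the two colours. We obtain a closed connected orientable cone-manifold $X_j$, with cone angles $4\vartheta$ or $4\pi-4\vartheta$. These tend to $2\pi$ as $m\to\infty$, and the singular locus has volume at most $V$. Each ball of radius $L$ in $Q$ is a ball in $\Hy^n$, in a half-space or in a wedge, so $X_j$ is $L$-thick.

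\subsection{Absence of a hyperbolic metric}

The following lemma completes the proof of Proposition \ref{examples}.

\begin{Lem}
For large $m$, at least one $X_j$ is not homotopy equivalent to a closed hyperbolic manifold.
\end{Lem}

\begin{proof}
Suppose that they all are. We first replace each $Q_j$ by a hyperbolic manifold with right-angled corners.

Give $X_j$ the negatively curved metric of Lemma \ref{smooth}. Let $G$ be the group of all lifts of the action of $(\Z/2)^2$ to the universal cover $\tilde X_j$. A lift $\tilde Q_j$ of $Q_j$ is a chamber for the group $G_0$ generated by the reflections in its walls, and $G=G_0\rtimes\pi_1Q_j$. Two distinct walls are disjoint or orthogonal, and walls of the same colour are disjoint.

By Mostow rigidity, the action of $\pi_1X_j$ on $\Hy^n$ extends to a proper cocompact action of $G$, and the boundary homeomorphism $\partial\tilde X_j\to\partial\Hy^n$ is $G$-equivariant. The reflection in a wall fixes exactly an $(n-2)$-sphere at infinity, so it acts on $\Hy^n$ as the reflection in a hyperplane. Orthogonal walls give commuting reflections, hence orthogonal hyperplanes. Disjoint walls give reflections generating an infinite group, hence disjoint hyperplanes.

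To the side of a wall containing $\tilde Q_j$, the boundary homeomorphism associates a half-space of $\Hy^n$. If two walls are disjoint, each of the two half-spaces contains the boundary of the other. Let $\tilde Q'_j$ be the intersection of all these half-spaces. If two walls meet, any third wall is disjoint from one of them, so the intersection of the two hyperplanes lies in $\tilde Q'_j$. If a wall meets no other, its hyperplane lies in $\tilde Q'_j$. Thus $\tilde Q'_j$ is a right-angled polyhedron with the same faces and corners as $\tilde Q_j$.

By Poincar\'e's theorem, $\tilde Q'_j$ is a fundamental domain for $G_0$. So $Q'_j=\pi_1Q_j\backslash\tilde Q'_j$ is a compact hyperbolic manifold with right-angled corners. Both chambers, their faces and their corners are convex, with the same stabilizers. Hence there is a homotopy equivalence $Q_j\to Q'_j$ which restricts to homotopy equivalences on all faces and corners. Using the identity on the components without corners, we obtain a map $\psi:Q\to Q'$.

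The faces of $Q$ and $Q'$ are compact hyperbolic manifolds of dimension $n-1\geq3$, with totally geodesic (possibly empty) boundary. By Mostow rigidity applied to their doubles, $\psi$ is homotopic on each face, as a map of pairs, to an isometry. Two such isometries agree on a common corner, because homotopic isometries between closed hyperbolic manifolds of dimension at least $2$ are equal. Using geodesic homotopies, we may therefore assume that $\psi$ is an isometry on every face.

Now transport by $\psi$ the face pairing that recovers $M$ from $Q$. Four right angles meet around each corner, so $Q'$ glues to a closed hyperbolic manifold $M'$. The map $\psi$ descends to a homotopy equivalence $M\to M'$, which sends $Z_1$ and $Z_2$ to totally geodesic hypersurfaces meeting orthogonally. By Mostow rigidity it is homotopic to an isometry, and so $\vartheta=\pi/2$. This is a contradiction.
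\end{proof}

\section{Einstein metrics near a metric of almost constant curvature}\label{einstein}

We use the notation of \cite{Besse}. On symmetric $2$-tensors, let $\Delta_L$ be the Lichnerowicz Laplacian of $g$, and put
$$Ph=\Delta_Lh+2(n-1)h=\na\n h-2h+2(\tr h)g+T(g)*h .$$
Here $*$ denotes a universal bilinear contraction. The first lemma is Koiso's estimate.

\begin{Lem}\label{koiso}
If $(X,g)$ is closed, $n\geq3$, and $\sup|T(g)|$ is small enough, then $\int\<Ph,h\>\geq c\|h\|_{H^1}^2$.
\end{Lem}

\begin{proof}
The Weitzenb\"ock formula of \cite[\S12.69]{Besse} reads
$$\na\n h=(\delta^\n d^\n+d^\n\delta^\n)h+nh-(\tr h)g+T(g)*h .$$
Write $h=h_0+ug$ with $h_0$ trace-free. Then $\|\n h_0\|^2\geq(n-C\sup|T(g)|)\|h_0\|^2$, while
$$\int\<Ph,h\>\geq\|\n h_0\|^2-2\|h_0\|^2+\|\n(ug)\|^2+2(n-1)\|ug\|^2-C\sup|T(g)|\,\|h\|^2 .$$
The result follows since $n>2$.
\end{proof}

\begin{Prop}\label{perturb}
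Let $(X,\hat g)$ be closed with $\inj(\hat g)\geq i$. If $\delta=\|T(\hat g)\|_{C^3}+\|T(\hat g)\|_{L^2}$ is small in terms of $n$ and $i$, then $X$ has an Einstein metric $g$ with
$$\|g-\hat g\|_{C^{2,1/2}}+\|g-\hat g\|_{H^2}\leq C\delta .$$
\end{Prop}

\begin{proof}
Let $b_{\hat g}=\delta_{\hat g}+\frac12d\tr_{\hat g}$ be the Bianchi operator. For $g=\hat g+h$, write
$$\Phi(h)=\ric(g)+(n-1)g+\delta_g^*b_{\hat g}(h)=\Phi(0)+\tfrac12Ph+\mathcal{Q}(h).$$
Let $E_2=C^{2,1/2}\cap H^2$ and $E_0=C^{0,1/2}\cap L^2$, each with the sum of the two norms. Then $\|\Phi(0)\|_{E_0}\leq C\delta$.

By Lemma \ref{koiso}, $P$ is invertible and $\|h\|_{L^2}\leq C\|Ph\|_{L^2}$. Local elliptic estimates, in charts of uniform size, give
$$\|h\|_{H^2}\leq C\|Ph\|_{L^2},\qquad\|h\|_{C^{2,1/2}}\leq C\big(\|Ph\|_{C^{0,1/2}}+\|h\|_{L^2}\big).$$
So $P^{-1}:E_0\to E_2$ has norm at most $C$. The remainder $\mathcal{Q}$ is a smooth function of $(h,\n h,\n^2h)$ vanishing to second order. For small $h,h'$ it therefore satisfies
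$$\|\mathcal{Q}(h)-\mathcal{Q}(h')\|_{E_0}\leq C\big(\|h\|_{E_2}+\|h'\|_{E_2}\big)\|h-h'\|_{E_2}.$$

The contraction principle gives a zero $h$ of $\Phi$ with $\|h\|_{E_2}\leq C\delta$, and $h$ is smooth by elliptic regularity. Applying $b_g$ to the equation gives $(\na\n-\ric(g))\,b_{\hat g}(h)=0$. Since $\ric(g)<0$, the form $b_{\hat g}(h)$ vanishes, and $g$ is Einstein.
\end{proof}

\begin{Thm}\label{exist}
For every $n\geq4$ and $\eps>0$ there is a closed orientable Einstein $n$-manifold with $|\sec+1|\leq\eps$, $\int|W|^2\leq\eps$ and $\inj\geq1/\eps$, which is not homotopy equivalent to a closed hyperbolic manifold.
\end{Thm}

\begin{proof}
Take $L=\max(10,4/\eps)$ in Proposition \ref{examples}. This fixes $V$. Then choose $\eta$ small, and apply Lemma \ref{smooth} and Proposition \ref{perturb}. The Weyl tensor of the resulting Einstein metric $g$ is $O(\eta(1+\sqrt V))$, both in $C^0$ and in $L^2$. In negative curvature, the injectivity radius is half the length of the shortest non-contractible loop. Hence $\inj(g)\geq\frac12\inj(\hat g)\geq1/\eps$.
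\end{proof}

We also need local rigidity with a constant independent of the volume. The gauge is fixed by inverting $\na\n+(n-1)$, the operator of the normalization equation in \cite{Mon}.

\begin{Prop}\label{local}
There is $\delta=\delta(n,i)>0$ with the following property. Let $g_0,g$ be metrics on a closed manifold $X$, both Einstein with constant $-(n-1)$. Suppose that $\inj(g_0)\geq i$, $|W(g_0)|\leq\delta$ and $\|g-g_0\|_{C^3}\leq\delta$. Then there is an isometry $(X,g)\to(X,g_0)$ homotopic to the identity.
\end{Prop}

\begin{proof}
All derivatives of the curvature of $g_0$ are uniformly bounded, since $g_0$ is Einstein. For a small vector field $U$, let $\phi_U(x)=\exp^{g_0}_xU(x)$. Let $\tau(U)$ be the tension field of $\phi_U:(X,g)\to(X,g_0)$, brought back to $x$ by parallel transport.

Near $0$, the map $\tau:C^{3,1/2}\to C^{1,1/2}$ is smooth with uniformly bounded second derivative, and $\tau(0)=O(\delta)$. Its differential at $0$ is $-(\na\n+n-1)+O(\delta)$. This has a uniformly bounded inverse, by the maximum principle and the Schauder estimates. So $\phi_U$ is harmonic for some $U$ with $\|U\|_{C^{3,1/2}}\leq C\delta$. This map is a local diffeomorphism homotopic to the identity, hence a diffeomorphism.

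Write $(\phi_U)_*g=g_0+h$, so that $\|h\|_{C^2}\leq C\delta$. The identity map from $g_0+h$ to $g_0$ is harmonic. In this gauge the two Einstein equations give
$$|Ph|\leq C\big(|h||\n^2h|+|\n h|^2+|h|^2\big),$$
where $P$ is the operator of $g_0$. Pairing with $h$ and using Lemma \ref{koiso}, we get $c\|h\|_{H^1}^2\leq C\delta\|h\|_{H^1}^2$. Hence $h=0$.
\end{proof}

\section{Some reminders on natural maps}\label{natural}

From now on $n=4$. Let $X$ and $Y$ be closed oriented Riemannian $4$-manifolds, with $X$ negatively curved and $\ric\geq-3$ on $Y$. Let $f:Y\to X$ be continuous. The following construction is that of \cite{BCG,BCG96}.

For $\xi\in\partial\tilde X$, let $B_\xi$ be a Busemann function and $N_\xi=\n B_\xi$. By the stable manifold theorem for the geodesic flow, $N_\xi$ is smooth, and its derivatives are continuous in $(x,\xi)$. They are bounded because $X$ is compact. Let $\lambda_x$ be the visual probability measure on $\partial\tilde X$ seen from $x$.

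Fix $s\in(3,4)$. By Bishop's inequality, for each $y\in\tilde Y$ there is a probability measure on $\tilde Y\times\partial\tilde X$ of the form
$$dm_y(z,\xi)=\mathrm{const}(y)\,e^{-s\rho_z(y)}\,d\lambda_{\tilde f(z)}(\xi)\,dz,\qquad\rho_z=d(z,\cdot).$$
Its marginal on $\partial\tilde X$ has no atoms, so there is a unique point $F(y)$ at which
\begin{equation}\label{bary}
\int dB_\xi\,dm_y=0 .
\end{equation}
The map $F$ is $C^1$ and equivariant. It descends to the \emph{natural map} $F:Y\to X$, which is homotopic to $f$.

Define linear maps $\cA:T_yY\to L^2(m_y)$ and $\cB:T_{F(y)}X\to L^2(m_y)$ by
$$(\cA u)(z,\xi)=d\rho_z(u),\qquad(\cB u)(z,\xi)=dB_\xi(u).$$
Both have Hilbert--Schmidt norm $1$. Put
$$H=\cB^*\cB,\qquad K=\int\n N_\xi\,dm_y .$$
These are symmetric endomorphisms of $T_{F(y)}X$, with $\tr H=1$, $0\leq H<I$ and $K>0$. Differentiating \eqref{bary} gives
\begin{equation}\label{dF}
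K\,dF=s\,\cB^*\cA .
\end{equation}

We measure the distance to the equality case of \cite{BCG} by the bounded function $\df\geq0$ on $Y$ defined by
$$\df^2=|H-\tfrac14I|^2+\min_R|\cA-\cB R|^2 .$$
The minimum is over orientation-preserving isometries $R:T_yY\to T_{F(y)}X$. Below, $R$ denotes a minimizer.

\begin{Lem}\label{algebra}
The quantity $J=81\det(\cB^*\cA)/\det(I-H)$ satisfies
$$|J|\leq1,\qquad J=1+O(\df),\qquad J\leq1-c\,\df^2 .$$
\end{Lem}

\begin{proof}
Write $\cB=EH^{1/2}$, with $E$ an isometric embedding. Then $J=J_1J_2$, where
$$J_1=\frac{81}{16}\,\frac{\sqrt{\det H}}{\det(I-H)},\qquad J_2=16\det(E^*\cA).$$

By \cite[Appendix B]{BCG}, $J_1\leq1$, with equality only for $H=\frac14I$. This maximum is non-degenerate, since the second derivative of $\frac12\log t-\log(1-t)$ at $t=\frac14$ is $-8+\frac{16}9$. Moreover $J_1\to0$ when the smallest eigenvalue of $H$ tends to $0$. So $J_1\leq1-c|H-\frac14I|^2$.

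Since $|E^*\cA|\leq1$, we have $|J_2|\leq1$. Let $\mu_1\geq\mu_2\geq\mu_3\geq|\mu_4|$ be the singular values of $E^*\cA$, where $\mu_4$ is given the sign of the determinant. Then
$$e^2:=\min_{R'}|\cA-\tfrac12ER'|^2=2-\textstyle\sum\mu_k\in[0,2],$$
the minimum being again over orientation-preserving isometries. Either $J_2\leq0$, or $J_2\leq(1-e^2/2)^4$ by the inequality of arithmetic and geometric means. In both cases $J_2\leq1-e^2/2$.

As $|\cA-\cB R|\leq e+2|H-\frac14I|$, this proves the last inequality of the lemma. The middle statement follows from $\cB^*\cA=\frac14R+O(\df)$ when $\df$ is small, and from $|J|\leq1$ otherwise.
\end{proof}

\section{Horospheres, an integration by parts, and the volume inequality}\label{ipp}

We keep the notation of section \ref{natural}. We now assume that $X$ is Einstein, that $\inj(X)\geq i$, and that $|W|\leq\delta$ on $X$, where $\delta$ is small in terms of $i$. Define on $X$, and by lifting on $\tilde X$,
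$$w(x)=\max_{x'\in X}e^{-\frac74d(x,x')}|W(x')| .$$
Then $|W|\leq w\leq\delta$ and $w(x')\leq e^{\frac74d(x,x')}w(x)$. Any exponent strictly between $\frac32$ and $2$ would do. The lower bound is used in Lemma \ref{wL2} and the upper bound in Lemma \ref{horo}.

\subsection{The shape of horospheres}

\begin{Lem}\label{wL2}
We have $\int_Xw^2\leq C\int_X|W|^2$.
\end{Lem}

\begin{proof}
On an Einstein manifold, $\na\n W=\Rm*W$. The local elliptic estimate therefore gives
\begin{equation}\label{meanvalue}
|W(x')|^2\leq C\int_{B(x',1)}|W|^2 .
\end{equation}
Hence $w(x)^2\leq C\int_Xe^{-\frac72d(x,x')}|W(x')|^2dx'$. Balls of radius $r$ have volume at most $Ce^{3r}$, so $\int_Xe^{-\frac72d(x,x')}dx\leq C$. Integrating in $x$ gives the result.
\end{proof}

Write
$$\n N_\xi=I-dB_\xi\otimes N_\xi+S_\xi,\qquad q_\xi=-\tr S_\xi .$$
The endomorphism $S_\xi$ is symmetric and annihilates $N_\xi$. The horospheres centred at $\xi$ have mean curvature $3-q_\xi$.

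\begin{Lem}\label{horo}
For all $\xi$, we have $|S_\xi|\leq Cw$ and $\dv(q_\xi N_\xi)=q_\xi+O(w^2)$.
\end{Lem}

\begin{proof}
We drop the index $\xi$. The Riccati equation for the horospheres is
\begin{equation}\label{riccati}
\n_NS+2S+S^2+W_N=0,
\end{equation}
where $W_N$ is the Jacobi operator of $W$ in the direction $N$. By Hessian comparison, $|S|\leq C\delta$.

Let $\gamma$ be the ray from $x$ to $\xi$. Its velocity is $-N$. Since $S$ is bounded, \eqref{riccati} gives, in a parallel frame,
$$S(x)=-\int_0^\infty e^{-2t}\,(S^2+W_N)(\gamma(t))\,dt .$$
If $W\equiv0$, then $S\equiv0$. Otherwise $w$ has a positive minimum, so $A=\sup|S|/w$ is finite. From $w(\gamma(t))\leq e^{7t/4}w(x)$ we get $A\leq C\delta A+C$. Thus $A\leq C$.

The operator $W_N$ is trace-free, so the trace of \eqref{riccati} is $N\cdot q=-2q+|S|^2$. Therefore
$$\dv(qN)=-2q+|S|^2+q(3-q)=q+O(w^2).\qedhere$$
\end{proof}

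The function $q_\xi$ is quadratic in $W$, but it need not be $O(w^2)$. It records curvature met at distance $t$ along the ray with the weight $e^{-2t}$, and this is too slow a decay against the volume growth $e^{3t}$. It will be dealt with in Lemma \ref{parts}.

\subsection{The Jacobian of the natural map}

On $Y$ we write $w$ for $w\circ F$, and we put
$$a=(s/3)^4,\qquad\bar q(y)=\int q_\xi(F(y))\,dm_y=O(w).$$
By Lemma \ref{horo}, $K=I-H+\bar S$, with $|\bar S|\leq Cw$ and $\tr\bar S=-\bar q$. Since $S_\xi N_\xi=0$, we also have
$$(1-Cw)(I-H)\leq K\leq(1+Cw)(I-H).$$
So $D=\det(I-H)/\det K$ is $1+O(w)$ everywhere. By \eqref{dF} and Lemma \ref{algebra},
\begin{equation}\label{jac0}
\Jac F=aJD=a+O(\df+w).
\end{equation}

Let $\Omega\subset Y$ be the open set where $|H-\frac14I|<\frac14$. There $K^{-1}$ is bounded, and \eqref{dF} gives
\begin{equation}\label{good}
dF=\tfrac s3R+O(\df+w),\qquad|dF|\leq C,\qquad|\n H|\leq C\qquad\text{on }\Omega .
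\end{equation}
The last bound follows by differentiating $H=\int dB_\xi\otimes N_\xi\,dm_y$, since the logarithmic derivative of the density of $m_y$ is at most $2s$.

Let $\zeta:Y\to[0,1]$ be a fixed smooth function of $|H-\frac14I|^2$, equal to $1$ where $|H-\frac14I|\leq\frac18$ and supported in $\Omega$. On $\Omega$ we have $(I-H)^{-1}=\frac43I+O(\df)$. Where $\zeta<1$ we have $\df\geq\frac18$, so that $w=O(w\df)$. Hence, on all of $Y$,
$$D=1+\tfrac43\zeta\bar q+O(w\df+w^2).$$
Writing $JD=J+(D-1)+(J-1)(D-1)$ and using Lemma \ref{algebra}, we obtain
\begin{equation}\label{jac}
a^{-1}\Jac F\leq1-c\,\df^2+\tfrac43\zeta\bar q+C(w\df+w^2).
\end{equation}

\subsection{Integration by parts}

\begin{Lem}\label{parts}
We have $\big|\int_Y\zeta\bar q\,\big|\leq C\int_Y(w\df+w^2)$.
\end{Lem}

\begin{proof}
Every $C^1$ section $U$ of $F^*TX$ satisfies
\begin{equation}\label{stokes}
\int_Y\tr\big(\adj(dF)\circ\n U\big)=0,
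\end{equation}
where $\adj$ denotes the adjugate matrix. To see this, consider the smooth $3$-form on $TX$ whose value at a vector $u$ is the pull-back of $\iota_u\vol_X$. The integrand in \eqref{stokes} is the pull-back of its exterior derivative by the $C^1$ map $U:Y\to TX$.

We apply \eqref{stokes} to $U=\zeta Z$, where
$$Z(y)=\int(q_\xi N_\xi)(F(y))\,dm_y .$$
This section is $C^1$ and is $O(w)$. By \eqref{good}, the term containing $d\zeta$ is $O(w)$. It is supported where $\df\geq\frac18$, so it is $O(w\df)$.

On $\Omega$ we have $\n Z=\Lambda_1+\Lambda_2$, where
\begin{align*}
\Lambda_1u&=\int\n_{dF(u)}(q_\xi N_\xi)\,dm_y,\\
\Lambda_2u&=-s\int q_\xi N_\xi\Big(\cA u-\int\cA u\,dm_y\Big)dm_y .
\end{align*}
Since $dF\circ\adj(dF)=(\Jac F)I$, Lemma \ref{horo} and \eqref{jac0} give
$$\tr(\adj(dF)\Lambda_1)=\Jac F\int\dv(q_\xi N_\xi)\,dm_y=a\bar q+O(w\df+w^2).$$

By \eqref{bary}, the function $\cB Ru$ has mean zero. So the bracket in $\Lambda_2u$ differs from $\cB Ru$ by at most $\df|u|$ in $L^2(m_y)$, and
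$$\Lambda_2u=-s\int q_\xi\<N_\xi,Ru\>N_\xi\,dm_y+O(w\df|u|).$$
By \eqref{good}, $\adj(dF)=(s/3)^3R^{-1}+O(\df+w)$. Therefore
$$\tr(\adj(dF)\Lambda_2)=-3a\bar q+O(w\df+w^2).$$

Altogether, the integrand in \eqref{stokes} is $-2a\zeta\bar q+O(w\df+w^2)$. This proves the lemma.
\end{proof}

\begin{Thm}\label{volume}
Let $X$ be as in this section. Let $Y$ be a closed oriented $4$-manifold with $\ric\geq-3$, and let $f:Y\to X$ have degree one. Then for every $s\in(3,4)$,
$$c\int_Y\df^2\leq\vol Y-(3/s)^4\vol X+C\int_X|W|^2 .$$
In particular, $\vol Y\geq\vol X-C\int_X|W|^2$.
\end{Thm}

\begin{proof}
We have $\int_Y\Jac F=\vol X$. Integrate \eqref{jac}, use Lemma \ref{parts}, and absorb the term $w\df$ by Young's inequality. This gives
$$c\int_Y\df^2\leq\vol Y-a^{-1}\vol X+C\int_Yw^2 .$$
By \eqref{jac0}, $\Jac F\geq\frac12-C\df^2$. Since $F$ has degree one,
$$\int_Xw^2=\int_Yw^2\Jac F\geq\frac12\int_Yw^2-C\delta^2\int_Y\df^2 .$$
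For $\delta$ small, these two inequalities and Lemma \ref{wL2} give the first statement. The second follows by letting $s\to3$.
\end{proof}

\section{Global rigidity in dimension four}\label{rigid}

We use three classical facts about a closed oriented $4$-manifold with $\ric=-3g$.

\begin{enumerate}
\item[(a)] \emph{The Gauss--Bonnet formula} \cite[\S6.31]{Besse}. If $|W|$ is the norm of $W$ as an endomorphism of $\Lambda^2$, then $8\pi^2\chi=\int|W|^2+6\vol$.

\item[(b)] \emph{$\eps$-regularity} \cite{And89,BKN}. For each $v>0$ there are $\eps_1,C_1>0$ as follows. If $r\leq1$, $\vol B(y,r)\geq vr^4$ and $\int_{B(y,r)}|\Rm|^2\leq\eps_1$, then $|\Rm|\leq C_1r^{-2}$ on $B(y,r/2)$.

\item[(c)] \emph{Gromov's isolation theorem} \cite[\S0.5]{Gro}. There is $v_0>0$ such that, if all unit balls have volume at most $v_0$, then the simplicial volume vanishes.
\end{enumerate}

Note that $\int_{B(y,r)}|\Rm|^2\leq C\int|W|^2+Cr^4$. So (b), together with the Bishop--Gromov inequality and Cheeger--Gromov compactness, has the following consequence. Consider a sequence of pointed manifolds as above, with $\int|W|^2\to0$, whose unit balls about the base points have volume bounded below. Then a subsequence converges smoothly to a complete hyperbolic manifold.

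\begin{Thm}\label{main}
For every $i>0$ there is $\eps>0$ with the following property. Let $(X,g_0)$ be a closed oriented $4$-manifold with $\ric(g_0)=-3g_0$, $\inj(g_0)\geq i$ and $\int_X|W|^2\leq\eps$. Let $(Y,g)$ be any closed oriented Einstein $4$-manifold with $\chi(Y)\leq\chi(X)$. Then every map $Y\to X$ of degree one is homotopic to a homothety.
\end{Thm}

\begin{proof}
Suppose not. Then there are counterexamples $f_k:(Y_k,g_k)\to(X_k,g_{0,k})$ with $\int_{X_k}|W|^2\to0$. The bound on the injectivity radius gives a uniform lower bound for the volume of unit balls in $X_k$ \cite{Croke}. By (b) and \eqref{meanvalue}, $\sup_{X_k}|W|\to0$. So for large $k$ the manifold $X_k$ is negatively curved and section \ref{ipp} applies.

The group $\pi_1Y_k$ surjects onto $\pi_1X_k$, so it has exponential growth. The Einstein constant of $g_k$ is therefore negative, and we rescale it to $-3$. The simplicial volume of $Y_k$ is at least that of $X_k$, which is positive \cite{Gro}.

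\medskip\noindent
\emph{Step 1: the integral estimate.} Choose $s_k\to3$ with $(1-(3/s_k)^4)\vol X_k\to0$, and let $F_k$ be the corresponding natural maps. By (a),
$$\int_{Y_k}|W|^2+6(\vol Y_k-\vol X_k)\leq\int_{X_k}|W|^2 .$$
Combined with Theorem \ref{volume}, this gives
\begin{equation}\label{small}
\int_{Y_k}|W|^2+\int_{Y_k}\df^2\longrightarrow0 .
\end{equation}

\medskip\noindent
\emph{Step 2: limits at non-collapsed points.} Let $y_k\in Y_k$ be points with $\vol B(y_k,1)$ bounded below. After passing to a subsequence, $(Y_k,y_k)$ and $(X_k,F_k(y_k))$ converge smoothly to complete hyperbolic manifolds $Y_\infty$ and $X_\infty$, with $\inj X_\infty\geq i$. We claim that the maps $F_k$ subconverge to a Riemannian covering.

By \eqref{good}, there is a uniform $r_0>0$ such that $\Omega$ contains the $r_0$-neighbourhood of $\{\df\leq\frac18\}$. By \eqref{small}, the volume of $\{\df>\frac18\}$ tends to $0$. On the other hand, balls of radius $r_0$ at bounded distance from $y_k$ have volume bounded below. So every ball of fixed radius about $y_k$ eventually lies in $\Omega$, where $|dF_k|\leq C$. (This way of obtaining a Lipschitz bound comes from \cite{BCG}.) Hence the $F_k$ subconverge locally uniformly to a Lipschitz map $F_\infty:Y_\infty\to X_\infty$.

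By \eqref{good} and \eqref{small}, the distance from $dF_k$ to the set of orientation-preserving isometries tends to $0$ in $L^2_{loc}$. Lower semicontinuity shows that the operator norm of $dF_\infty$ is at most $1$. Weak continuity of Jacobians shows that $\Jac F_\infty=1$. So $dF_\infty$ is almost everywhere an orientation-preserving isometry.

By the Liouville theorem of Reshetnyak \cite{Res}, such a map is a M\"obius transformation in conformal charts. Thus $F_\infty$ is a smooth local isometry. Since $Y_\infty$ is complete, it is a covering. In particular $\inj Y_\infty\geq i$.

\medskip\noindent
\emph{Step 3: there are no collapsed points.} Let $v_1$ be the volume of a hyperbolic ball of radius $\min(i,1)$, and fix a positive $v<\min(v_0,v_1)$. By Step 2, for large $k$ no unit ball in $Y_k$ has volume exactly $v$. By (c), some unit ball has volume greater than $v$. Since $Y_k$ is connected, all of them do. So Step 2 applies to every sequence of base points.

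\medskip\noindent
\emph{Step 4: conclusion.} Let $\Psi_k(y)$ be the centre of mass of $F_k$ over $B(y,i/4)$, for a fixed smooth, compactly supported radial weight. It is computed in the universal covers. The map $\Psi_k:Y_k\to X_k$ is smooth and homotopic to $F_k$.

In each limit of Step 2, the metrics converge smoothly and $F_k$ converges locally uniformly. So $\Psi_k$ converges smoothly to the corresponding regularization of $F_\infty$. By the symmetry of hyperbolic balls, this regularization is $F_\infty$ itself. Since the base points are arbitrary,
$$\|\Psi_k^*g_{0,k}-g_k\|_{C^3(Y_k)}\longrightarrow0 .$$
For large $k$ the map $\Psi_k$ is therefore a covering of degree one, hence a diffeomorphism. By Proposition \ref{local}, it is homotopic to an isometry. This contradicts the choice of $f_k$.
\end{proof}

\begin{Cor}\label{unique}
There are infinitely many closed $4$-manifolds $X$, pairwise not homotopy equivalent, with the following properties.
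\begin{enumerate}
\item Up to scaling and diffeomorphism, $X$ has exactly one Einstein metric. This metric has negative sectional curvature and holonomy $SO(4)$.
\item A closed smooth $4$-manifold homotopy equivalent to $X$ has an Einstein metric only if it is diffeomorphic to $X$.
\item $X$ is not homotopy equivalent to any closed locally symmetric space.
\end{enumerate}
\end{Cor}

\begin{proof}
Take the manifolds of Theorem \ref{exist} with $n=4$ and $\eps\to0$. Their volumes tend to infinity. As their curvature is pinched, so do their simplicial volumes \cite{Gro}. They therefore represent infinitely many homotopy types.

For $\eps$ small, Theorem \ref{main} applies with $i=1$. It gives the uniqueness in 1, and it gives 2. The curvature operator is close to $-\mathrm{Id}$, hence invertible, so the holonomy is $SO(4)$.

Finally, suppose that a closed locally symmetric space is homotopy equivalent to $X$. It is then aspherical with Gromov-hyperbolic fundamental group, so it has rank one and is Einstein. By Theorem \ref{main} it is homothetic to $X$, and the pinching forces it to be real hyperbolic. This is excluded by Theorem \ref{exist}.
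\end{proof}

\end{document}
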